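\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}

\begin{document}

\title{Rotation Segments of Torus Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which line segments are rotation sets of homeomorphisms of
the two-torus. Besides the two families predicted by Franks and
Misiurewicz there is exactly one more: all the segments on lines of
irrational slope without rational points. A generic segment is the
rotation set of a homeomorphism, but of no diffeomorphism. The
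obstructions come from prime ends, and the examples from perturbations
near long closed curves.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Write $\HH$ for the group of homeomorphisms of $\R^2$ that commute with
integer translations. These are the lifts of the homeomorphisms of $\T^2$
homotopic to the identity. The {\em rotation set} $\rho(F)$ of $F\in\HH$
is the set of limits of sequences $(F^{n_k}(z_k)-z_k)/n_k$ with
$n_k\to\infty$. It is compact and convex \cite{MZ89}, and a basic problem
is to decide which convex sets occur. Every point does, so for sets with
empty interior the problem concerns segments. A {\em segment} will always
be compact, with distinct endpoints. The literature contains the following
results.

\begin{itemize}
\item[R1] A segment is a rotation set if it has rational slope and
contains a rational point, or if it has irrational slope and a rational
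endpoint. Franks and Misiurewicz \cite{FM90} conjectured that no other
segment occurs.

\item[R2] Avila announced a counterexample in 2014: a minimal smooth
diffeomorphism whose rotation set is a segment of irrational slope with no
rational point. It is unpublished; see the accounts in \cite{KPS,Koc}.

\item[R3] No segment of irrational slope with a rational point in its
relative interior is a rotation set. This is a theorem of Le Calvez and
Tal \cite{LT18}.

\item[R4] Segments of rational slope without rational points have been
excluded under additional hypotheses. Koropecki, Passeggi and Sambarino
\cite{KPS} treated extensions of irrational rotations, following J\"ager
and Passeggi \cite{JP15}. Kocsard \cite{Koc} treated minimal maps, and
Passeggi and Sambarino \cite{PS20} maps with bounded deviations. An
earlier proof for diffeomorphisms \cite{Kw02} has a flaw, as reported in
\cite{KPS}.

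\item[R5] The case in R4 is equivalent, by a projective transformation, to
that of a segment of irrational slope whose line has a rational point
outside the segment. This is due to Kwapisz \cite{Kw02} and to B\'eguin,
Crovisier and Le Roux \cite{BCL}.
\end{itemize}

Avila's example shows that the conjectured list is too short, but it does
not say what the right list is. Our main result gives that list.

\begin{thm}\label{main}
Let $S$ be a segment on a line $\ell\subset\R^2$. There is an $F\in\HH$
with $\rho(F)=S$ if and only if one of the following holds:
\begin{itemize}
\item[(a)] $\ell$ has rational slope and contains a rational point;
\item[(b)] $\ell$ has irrational slope and an endpoint of $S$ is rational;
\item[(c)] $\ell$ has irrational slope and contains no rational point.
\end{itemize}
\end{thm}

In case (c) there is no Diophantine or Liouville condition on the line,
and no condition on the endpoints. This is special to homeomorphisms. We
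topologize the set of segments by their endpoints.

\begin{thm}\label{generic}
There is a residual set of segments each of which is the rotation set of
some $F\in\HH$, but of no $F\in\HH$ such that $F$ and $F^{-1}$ are locally
H\"older. In particular, none of them is the rotation set of a $C^1$
diffeomorphism.
\end{thm}

Our approach to the obstructions comes from Xia's work on generic
area-preserving maps \cite{Xia06}. He shows that a region without periodic
points is an annulus, replaces its wild boundary by circles of prime ends,
and uses the fact that the annulus and these circles have one common
rotation number. In our setting there need not be an invariant annulus, an
invariant area or any smoothness. We use instead a monotone family of
annuli that the map permutes. Their complements are built from the stable
sets at infinity of Kocsard and Pereira-Rodrigues \cite{KPR,Koc}. We show
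that every ergodic measure can be placed close to the prime ends of these
annuli, and so has to rotate with them.

The examples in case (c) are independent of that argument. As in
\cite{Xia06}, a rotation number is changed by a small perturbation in an
annulus around a closed curve. Here the annuli act as barriers for one map
and are crossed by a slightly faster one, and we repeat this at infinitely
many scales. That segments of type (c) can occur at all is Avila's
discovery. A hierarchy of sparse barriers also appears in Ziliotto's
counterexample in stochastic homogenization \cite{Zi17}.

We use the following facts from \cite{MZ89} without further comment. The
vectors $(F^n(z)-z)/n$ approach $\rho(F)$ uniformly in $z$. Each extreme
point of $\rho(F)$ equals $\int(F-\mathrm{id})\,d\mu$ for an ergodic
measure $\mu$ of the torus map. The set $\rho(F)$ is upper semicontinuous
in $F$. Finally, $\rho(F^q-p)=q\rho(F)-p$ for $p\in\Z^2$, and
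$\rho(AFA^{-1})=A\rho(F)$ for $A\in GL(2,\Z)$.

\section{Prime ends and a uniform extension lemma}

A homeomorphism of the sphere that carries one simply connected domain to
another extends to their prime end compactifications \cite{Ma82,Po92}. We
need this classical fact with estimates that do not depend on the domains.

Let $\D$ be the unit disk and fix $R\geq1$. Let $\mathcal D$ be the class
of simply connected domains $D\subset\C$ that contain $\D$ and omit a
point of modulus at most $R$. Let $\phi_D:\D\to D$ be the Riemann map with
$\phi_D(0)=0$ and $\phi_D'(0)>0$.

\begin{lem}\label{uniform}
(a) For each $r<1$, the branch of $\log(\phi_D(\omega)/\omega)$ that is
real at $0$ is bounded on $|\omega|\leq r$, uniformly in $D\in\mathcal D$.

(b) Let $\Gamma$ be a compact set of homeomorphisms of the Riemann sphere
fixing $0$. Consider the maps $h=\phi_{D'}^{-1}\circ g\circ\phi_D$, where
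$g\in\Gamma$, $D,D'\in\mathcal D$ and $g(D)=D'$. They extend to
homeomorphisms of $\overline\D$. These extensions and their inverses form
an equicontinuous family.
\end{lem}

\noindent{\em Proof}: The Schwarz lemma and Koebe's theorem give
$1\leq\phi_D'(0)\leq4R$. Part (a) follows from the compactness of the
class of normalized univalent functions.

For (b) we use the spherical metric and Wolff's length--area lemma
\cite[\S2.2]{Po92}. It states that, for a conformal map of a domain into
the sphere, a point $p$ and a small $\delta>0$, some circle about $p$ with
radius in $(\delta,\sqrt\delta)$ meets the domain in a set whose image has
length at most $C/\sqrt{\log(1/\delta)}$. The constant $C$ is absolute.

We first show that a connected set $E\subset D$ of small diameter has a
preimage $\phi_D^{-1}(E)$ of small diameter, uniformly in $D$. If $E$
meets $\{|\zeta|\leq1/2\}$, this is the Cauchy estimate for $\phi_D^{-1}$
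on $\D$. Otherwise apply Wolff's lemma to $\phi_D^{-1}$ at a point of $E$,
with $\delta$ equal to an upper bound for the diameter of $E$. We get a
circle that separates $E$ from $0$ and has a short preimage. Some
component of this preimage separates $\phi_D^{-1}(E)$ from $0$ in $\D$. By
(a) it avoids a fixed neighborhood of $0$, so it lies in a small closed
disk $\Delta$ not containing $0$. Since $\D\setminus\Delta$ is connected,
$\phi_D^{-1}(E)\subset\Delta$.

By (a), the maps $\phi_D$ are uniformly Lipschitz on $|\omega|\leq3/4$.
The previous paragraph then shows that the maps $h$, and likewise the maps
$h^{-1}$, are equicontinuous on $|\omega|\leq2/3$. In particular
$h(\{|\omega|\geq1/4\})$ avoids a fixed neighborhood of $0$.

Now let $1/2<|p|<1$. Wolff's lemma for $\phi_D$ gives a circle about $p$,
of radius in $(\delta,\sqrt\delta)$, whose intersection $Y$ with $\D$ has
a short image. So $g(\phi_D(Y))$ has small diameter, and hence so does
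$h(Y)$. The set $h(Y)$ separates the image of the $\delta$-neighborhood of
$p$ from $0$. As before, that image lies in a small disk. Thus the maps
$h$ have a common modulus of continuity on $\D$. The same holds for their
inverses, and (b) follows. \qed

\section{Periodic-point-free annuli}

In this section and the next, $F\in\HH$ satisfies
$\rho(F)\subset\R\times\{\alpha\}$ with $\alpha$ irrational. The induced
torus map $f$ then has no periodic points.

Identify $\R^2$ with $\C$, with coordinate $z=x+iy$. Let $\A=\C/\Z$, and
add its two ends $\pm\infty$ to obtain a sphere. Both $F$ and $T(z)=z+i$
act on this sphere and fix the ends.

For $t\in\R$, let $K_t$ be the component of $+\infty$ in the compact set
$$\{+\infty\}\cup\{z\in\A:\ y(F^n(z))\geq t+n\alpha\ \mbox{ for all }
n\in\Z\}.$$
Let $U_t$ be the component of $-\infty$ in the complement of $K_t$. It is
simply connected, and directly from the definition
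$$F(U_t)=U_{t+\alpha},\quad T(U_t)=U_{t+1},\quad \{y<t\}\subset U_t,\quad
U_s\subset U_t\ \mbox{ for }s<t.$$

\begin{lem}\label{hair}
The set $K_t$ contains a point with $y\leq t+3$.
\end{lem}

\noindent{\em Proof}: Fix $L\geq1$ and put
$\psi=\frac1N\sum_{j=0}^{N-1}y\circ F^j$. Then $\psi-y$ is bounded,
$\psi\circ T=\psi+1$, and $\psi\circ F-\psi=(y\circ F^N-y)/N$. For large
$N$ we therefore have $|\psi\circ F^n-\psi-n\alpha|\leq1$ whenever
$|n|\leq L$.

Let $V$ be the component of $+\infty$ in $\{\psi\geq0\}\cup\{+\infty\}$,
and let $m$ be the minimum of $y$ on $V$. For $|n|\leq L$, the set
$F^n(V)$ is connected, contains $+\infty$, and satisfies
$\psi\geq n\alpha-1$. Hence it lies in $T^k(V)$ with
$k=\lfloor n\alpha\rfloor-1$. It follows that
$y\circ F^n\geq m+n\alpha-2$ on $V$.

Translate $V$ by a power of $T$ so that $t+2\leq m<t+3$. We obtain a
continuum that contains $+\infty$ and a point with $y\leq t+3$, and on
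which $y\circ F^n\geq t+n\alpha$ for $|n|\leq L$. Any Hausdorff limit of
these continua as $L\to\infty$ lies in $K_t$. \qed

\medskip

In the coordinate $e^{-2\pi i(z-it)}$, the domain $U_t$ thus belongs to
$\mathcal D$ with $R=e^{6\pi}$. Let $\phi_t$ be its Riemann map. Let
$\tilde U_t\subset\C$ be the lift of the annulus
$U_t\setminus\{-\infty\}$, and let $H=\{\im w<0\}$. Then $\phi_t$ lifts to
the conformal map
$$\Phi_t:H\to\tilde U_t,\qquad
\Phi_t(w)=w+it+\frac i{2\pi}\log\frac{\phi_t(\omega)}\omega,\qquad
\omega=e^{-2\pi iw}.$$
We have $\Phi_t(w+1)=\Phi_t(w)+1$ and $\Phi_{t+1}=\Phi_t+i$. The real line
covers the circle of prime ends. For $N\geq1$ put
$$G^N_t=\Phi_{t+N\alpha}^{-1}\circ F^N\circ\Phi_t:H\to H.$$
These maps commute with $w\mapsto w+1$ and are $1$-periodic in $t$. By
Lemma \ref{uniform}, applied to the compact family
$z\mapsto F^N(z+it)-i(t+N\alpha)$, $0\leq t\leq1$, they extend to
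$\overline H$. Put $A_N(t)=G^N_t(0)$.

\begin{lem}\label{estimates}
(a) For each $\eta>0$ there is a constant $C(\eta)$ such that
$|\Phi_t(w)-w-it|\leq C(\eta)$ for all $t$, whenever $\im w\leq-\eta$.

(b) For each $N$, the function $\re(G_t^N(w)-w)$ is bounded in $(t,w)$.
There is an $\eta>0$, depending on $N$ but not on $t$, such that
\begin{equation}\label{near}
|\re(G_t^N(w)-w)-A_N(t)|\leq2\quad\mbox{ whenever }\im w\geq-\eta.
\end{equation}

(c) Outside a countable set $Z\subset\R$, the map $t\mapsto\Phi_t$ is
continuous for locally uniform convergence. The functions $A_N(t)$ and
$\Phi_t^{-1}(z)$ are Borel.
\end{lem}

\noindent{\em Proof}: Part (a) is Lemma \ref{uniform}(a).

The disk maps corresponding to $G_t^N$ fix $0$, and they and their
inverses are equicontinuous. This has two consequences. The maps $G_t^N$
are equicontinuous on the strip $-1\leq\im w\leq0$, and they send
$\{\im w\leq-1\}$ into $\{\im w\leq-\eta_0\}$ for a fixed $\eta_0>0$. For
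$\im w\leq-1$, part (a) now gives
$$|\re(G_t^N(w)-w)|\leq C(1)+C(\eta_0)+\max|F^N-\mathrm{id}|.$$
Equicontinuity extends the boundedness to the strip. On $\R$ the map
$G_t^N$ lifts an orientation-preserving circle homeomorphism, so
$|G_t^N(w)-w-A_N(t)|\leq1$ there. Equicontinuity then gives (\ref{near}).

For (c), use the fixed coordinate $e^{-2\pi iz}$. The domains $U_t$
increase with $t$, and so does their conformal radius at $0$. Let $Z$ be
its set of discontinuities, and let $t\to t_0\notin Z$. Of the Riemann
maps of $U_t$ and $U_{t_0}$, one is the other composed with a self-map of
$\D$ that fixes $0$ and whose derivative at $0$ tends to $1$. These
self-maps tend to the identity, so $\Phi_t\to\Phi_{t_0}$. It follows that
$\Phi_t^{-1}(z)$ is continuous in $(t,z)$ at points with $t\notin Z$. By
equicontinuity, $A_N$ is continuous outside $Z\cup(Z-N\alpha)$. Both
functions are therefore Borel. \qed

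\section{Lines of rational slope}

We now compare the invariant measures of $f$ with the motion of the prime
ends.

\begin{lem}\label{horizontal}
If $F\in\HH$ and $\rho(F)\subset\R\times\{\alpha\}$ with $\alpha$
irrational, then $\rho(F)$ is a point.
\end{lem}

\noindent{\em Proof}: Let $\mu$ be an ergodic measure of $f$, and let
$s=\int(x\circ F-x)\,d\mu$. We will show that, for every $N$,
\begin{equation}\label{goal}
\Big|Ns-\int_0^1A_N(t)\,dt\Big|\leq2.
\end{equation}
The integral does not depend on $\mu$. So any two ergodic measures have
the same $s$, and the lemma follows.

Fix $N$ and take $\eta$ as in (\ref{near}). We identify $\Z^2$-periodic
functions on $\C$ with functions on $\T^2$. Define
$$u(z)=\inf\{t:z\in\tilde U_t\}\in[-\infty,\infty).$$
This function is upper semicontinuous and satisfies
$$u(F(z))=u(z)+\alpha,\qquad u(z+1)=u(z),\qquad u(z+i)=u(z)+1.$$
By ergodicity, either $u$ is finite almost everywhere or $u=-\infty$
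almost everywhere. For $t>u(z)$ put
$$B(z,t)=\re\Phi_t^{-1}(z)-x(z).$$
Note that $B(z+1,t)=B(z+i,t+1)=B(z,t)$.

\medskip
{\em Case 1: $u$ is finite almost everywhere.} The function $u$ mod $1$
sends $\mu$ to a measure invariant under the rotation by $\alpha$, that
is, to Lebesgue measure. In particular $u(z)\notin Z$ for almost every
$z$. For $\ep>0$ put $w_\ep(z)=\Phi^{-1}_{u(z)+\ep}(z)$.

We claim that $\im w_\ep(z)\to0$ as $\ep\to0$ whenever $u(z)\notin Z$. If
not, Lemma \ref{estimates}(a) shows that $w_\ep(z)$ converges to some
$w\in H$ along a sequence $\ep\to0$. Then $\Phi_{u(z)}(w)=z$, by Lemma
\ref{estimates}(c). By the same continuity and Hurwitz's theorem,
$z\in\tilde U_t$ for all $t$ near $u(z)$, including some $t<u(z)$. This
contradicts the definition of $u$.

The function $B_\ep(z)=B(z,u(z)+\ep)$ is defined on the torus. Since
$w_\ep\circ F^N=G^N_{u+\ep}(w_\ep)$, we have
$$\re\big(G^N_{u+\ep}(w_\ep)-w_\ep\big)
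=(x\circ F^N-x)+(B_\ep\circ f^N-B_\ep).$$
The last term is bounded, because the other two are. Its integral is
therefore zero, as one sees by truncating $B_\ep$ and using dominated
convergence. So the left side has integral $Ns$.

On the other hand, $A_N(u+\ep)$ has integral $\int_0^1A_N\,dt$. The
difference between these two integrands is bounded uniformly in $\ep$. It
is at most $2$ on the set $\{\im w_\ep\geq-\eta\}$, whose measure tends to
$1$. This gives (\ref{goal}).

\medskip
{\em Case 2: $u=-\infty$ almost everywhere.} We may regard $B$ as a
function of $z\in\T^2$ and $h=y(z)-t\in\R$. In these coordinates the map
$(z,t)\mapsto(F(z),t+\alpha)$ is the skew product over $f$ with cocycle
$y\circ F-y-\alpha$, which has mean zero.

By Atkinson's theorem \cite{At76,Sc77}, the skew product of an ergodic
probability-preserving automorphism with an integrable real cocycle of
mean zero is conservative. So are its nonzero powers. Together with
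Birkhoff's theorem, this lets us choose $(z,t)$ with $u(z)=-\infty$ and
with the following properties, where $z_j=F^{jN}(z)$ and $t_j=t+jN\alpha$.
\begin{itemize}
\item[(i)] For every integer $k\geq0$, the sequence $B(z_j,t_j-k)$ has a
bounded subsequence as $j\to+\infty$, and another as $j\to-\infty$.
\item[(ii)] $x(z_j)=jNs+o(|j|)$ as $j\to\pm\infty$.
\item[(iii)] The forward and backward averages of $A_N(t_j)$ converge to
$\int_0^1A_N\,dt$.
\end{itemize}

Given $k$, put $w_j=\Phi^{-1}_{t_j-k}(z_j)$. By periodicity in $t$ we have
$w_{j+1}=G^N_{t_j}(w_j)$. Call $j$ {\em good} if $\im w_j\geq-\eta$, and
{\em bad} otherwise. If $j$ is good, then
\begin{equation}\label{good}
|\re(w_{j+1}-w_j)-A_N(t_j)|\leq2.
\end{equation}
If $j$ is bad, Lemma \ref{estimates}(a) gives
\begin{equation}\label{bad}
|\re w_j-x(z_j)|\leq C(\eta),\qquad y(z_j)\leq t_j-k+C(\eta).
\end{equation}
The second inequality shows that each fixed $j$ is good when $k$ is large.

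Suppose that, for some $k$, all $j\geq0$ are good. Sum (\ref{good}) from
$0$ to $j-1$, divide by $j$, and let $j\to\infty$ along the subsequence in
(i). Properties (ii) and (iii) give (\ref{goal}). The same argument
applies if all $j\leq0$ are good for some $k$.

Otherwise, for every large $k$, let $j_-<0<j_+$ be the bad indices closest
to $0$. Then $j_\pm\to\pm\infty$ as $k\to\infty$. Use (\ref{good}) for
$j_-<j<j_+$, the boundedness in Lemma \ref{estimates}(b) for $j=j_-$, and
(\ref{bad}) at the two ends. We obtain
$$\Big|x(z_{j_+})-x(z_{j_-})-\sum_{j=j_-}^{j_+-1}A_N(t_j)\Big|
\leq2(j_+-j_-)+C',$$
with $C'$ independent of $k$. Divide by $j_+-j_-$ and let $k\to\infty$.
Again (ii) and (iii) give (\ref{goal}). \qed

\section{Lines through one rational point}

The next lemma follows from Lemma \ref{horizontal} by the reduction R5 of
\cite{Kw02,BCL}. We include the short argument for the case we need.

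\begin{lem}\label{outside}
Let $S$ be a segment of irrational slope whose line contains a rational
point outside $S$. Then $S$ is not a rotation set.
\end{lem}

\noindent{\em Proof}: Suppose that $\rho(F)=S$. Replace $F$ by $F^q-p$,
where $p/q$ is the rational point, and conjugate by $-\mathrm{id}$ if
necessary. We may then assume that $S=\{s(1,\gamma):a\leq s\leq b\}$, with
$0<a<b$ and $\gamma$ irrational. Let $T_1,T_2$ be the two unit
translations.

For large $N$, the function $\xi=\frac1N\sum_{j=0}^{N-1}x\circ F^j$ is
proper on the cylinder $\R^2/T_2$ and satisfies
$a/2\leq\xi\circ F-\xi\leq2b$. Hence $F$ and $T_2$ generate a free,
properly discontinuous and cocompact action of $\Z^2$ on the plane. The
quotient is a closed surface with fundamental group $\Z^2$, so it is a
torus. Thus there is a homeomorphism $h$ of the plane with $hFh^{-1}=T_1$
and $hT_2h^{-1}=T_2$. The map $F'=hT_1h^{-1}$ belongs to $\HH$.

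Let $Q=[0,1]^2\cup h^{-1}([0,1]^2)$. Consider relations
\begin{equation}\label{relation}
T_1^n(z)=F^kT_2^l(z'),\qquad z,z'\in Q.
\end{equation}
Every $z\in Q$ and $n\geq1$ occur in such a relation. It implies
$$(F')^n(h(z))-h(z)=(k,l)+O(1),\qquad (n,-l)=F^k(z')-z'+O(1).$$
As $n\to\infty$, the second identity forces $k\to+\infty$ and
$l/n\to-\gamma$. By the first, $\rho(F')\subset\R\times\{-\gamma\}$.

For $s=a$ and for $s=b$, there is a point $z'\in[0,1]^2$ with
$(F^k(z')-z')/k\to s(1,\gamma)$. Write $F^k(z')=z+(n,-l)$ with
$z\in[0,1]^2$. This is a relation (\ref{relation}) with $k/n\to1/s$. So
$\rho(F')$ contains both $(1/a,-\gamma)$ and $(1/b,-\gamma)$, contrary to
Lemma \ref{horizontal}. \qed

\section{A lemma on quasi-periodic equations}

We turn to the examples. Let $\ell$ be the line
$\{(s,\gamma s+\beta):s\in\R\}$. It has irrational slope and no rational
point exactly when $1,\gamma,\beta$ are rationally independent. We assume
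this in the present section and the next.

Let $\VV$ be the set of continuous functions $v(x,y,t)$ on $\T^3$ that are
uniformly Lipschitz along the lines of direction $(1,\gamma,0)$. Let
$\mathrm{Lip}(v)$ be the Lipschitz constant along these lines, with $x$ as
parameter. For $v\in\VV$ consider the planar system
$$(\dot x,\dot y)=(0,\beta)+v(x,y,t)(1,\gamma).$$
The quantity $\xi=y-\gamma x-\beta t$ is conserved, so the system reduces
to the scalar equations
\begin{equation}\label{ode}
\dot x=v(x,\gamma x+\beta t+\xi,t),\qquad\xi\in\R.
\end{equation}
A {\em solution for $v$} means a solution of (\ref{ode}) for some $\xi$.
Solutions are unique and depend continuously on the initial point and on
$\xi$. So the time-one map $F_v$ of the planar system belongs to $\HH$,
and
$$\rho(F_v)=\{(s,\gamma s+\beta):r^-(v)\leq s\leq r^+(v)\}$$
for some numbers $r^-(v)\leq r^+(v)$. They have the following properties.

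\begin{itemize}
\item[P1] If $r<r^-(v)$ and $r'>r^+(v)$, there is a constant $C$ such that
$$r(t'-t)-C\leq x(t')-x(t)\leq r'(t'-t)+C$$
for every solution and all $t\leq t'$. Each of $r^\pm(v)$ is the limit of
$x(t)/t$, as $t\to+\infty$, for some solution.
\item[P2] If $v\leq v'$, then $r^\pm(v)\leq r^\pm(v')$.
\item[P3] For uniform convergence within $\VV$, the function $r^+$ is
upper semicontinuous and $r^-$ is lower semicontinuous.
\end{itemize}

Property P1 restates the general facts about rotation sets, and P2 is the
comparison principle for scalar equations. For P3, Gronwall's inequality
shows that $F_v$ depends continuously on $v$. It requires only the
Lipschitz constant of the limit.

\begin{lem}\label{jump}
For $v\in\VV$ and $\ep>0$ we have $r^+(v)\leq r^-(v+\ep)$.
\end{lem}

\noindent{\em Proof}: Take a solution $x_0(t)$ for $v$, with parameter
$\xi_0$, such that $x_0(t)/t\to r^+(v)$. Choose $\theta>0$ so that
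changing $y$ by at most $\theta$ changes $v$ by less than $\ep$.

Let $x(t)$ be any solution for $v+\ep$, with parameter $\xi$. Since
$\gamma$ is irrational, there is an integer $m$ such that $x_0(0)+m<x(0)$
and $\xi+\gamma m-\xi_0$ is within $\theta$ of an integer. Then $x_0(t)+m$
is a strict subsolution of the equation satisfied by $x(t)$. Therefore
$x(t)>x_0(t)+m$ for all $t\geq0$, and $\liminf x(t)/t\geq r^+(v)$. The
lemma follows from P1. \qed

\section{Maps along an irrational foliation}

Fix $a<b$. Call a pair $(v,g)$, with $v\in\VV$ and $g>0$ a constant,
{\em admissible} if
$$r^+(v)<a,\qquad r^-(v+g)>b.$$
The main step is to bring $v$ and $v+g$ arbitrarily close together while
keeping the pair admissible.

\begin{lem}\label{step}
Let $(v,g)$ be admissible and let $\ep>0$. There is an admissible pair
$(v',g')$ such that
$$g'<\ep,\qquad v\leq v',\qquad v'+g'\leq v+g,\qquad
\mathrm{Lip}(v'-v)\leq g,$$
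and $r^-(v')>a-\ep$. The last condition can be replaced by
$r^+(v'+g')<b+\ep$.
\end{lem}

\noindent{\em Proof}: We first locate a threshold. The function
$s\mapsto r^+(v+s)$ is nondecreasing, so only countably many of its values
are taken on a nontrivial interval. Choose $a'$ different from these
values, with $\max\{r^+(v),a-\ep\}<a'<a$. Put
$$s^*=\sup\{s:r^+(v+s)<a'\}.$$
By P3 we have $0<s^*<g$. For $s>s^*$, the choice of $a'$ gives
$r^+(v+s)>a'$. Applying Lemma \ref{jump} at a point between $s^*$ and $s$,
we also get $r^-(v+s)>a'$.

Put $s_1=s^*-g'/2$ and $s_2=s^*+g'/2$. Here $0<g'<\ep$ is taken so small
that $0<s_1<s_2<g$ and, by P3, $r^-(v+g-g')>b$. Choose $\kappa>0$ with
$[a'-\kappa,a'+\kappa]\subset(a-\ep,a)$ and
$$r^+(v+s_1)<a'-2\kappa,\qquad r^-(v+s_2)>a'+2\kappa.$$
Choose also $b_1$ with $b<b_1<r^-(v+g)$. By P1 there is a constant $W>0$
with the following property. If $|c-a'|\leq\kappa$, $X(t)=x(t)-ct$ and
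$t\leq t'$, then
\begin{align}
X(t')-X(t)&<W &&\mbox{for solutions for }v+s_1,\label{e1}\\
X(t')-X(t)&>-W &&\mbox{for solutions for }v+g-g',\label{e2}\\
X(t')-X(t)&>\kappa(t'-t)-W &&\mbox{for solutions for }v+s_2,\label{e3}\\
x(t')-x(t)&>b_1(t'-t)-W &&\mbox{for solutions for }v+g.\label{e4}
\end{align}

Next we build the barriers. For integers $j,k,l$, consider the function
$\tau=jx+ky+lt$ from $\T^3$ to $\R/\Z$. On the plane
$y=\gamma x+\beta t+\xi$ it equals
$$\tau=(j+k\gamma)x+(l+k\beta)t+k\xi.$$
By Kronecker's theorem, the vectors $(j+k\gamma,l+k\beta)$ are dense in
$\R^2$. We can therefore arrange that
$$j+k\gamma=1/D,\qquad l+k\beta=-c/D,\qquad|c-a'|\leq\kappa,$$
with $D>2W+2$ as large as we please. On each of these planes, $D\tau$ is
then $X=x-ct$ plus a constant, modulo $D$.

Take a $1$-Lipschitz function from $\R/D\Z$ to $[0,1]$ that equals $1$ on
$[0,W]$ and vanishes outside $[-1,W+1]$. Let $\chi$ be its composition
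with $D\tau$. At each time, $\chi$ is supported in annuli around closed
curves of $\T^2$. Define
$$v'=v+s_1\chi+(g-g')(1-\chi).$$
Then $v'+g'=v+s_2\chi+g(1-\chi)$. Hence
$$v\leq v',\qquad v+s_2\leq v'+g'\leq v+g,\qquad
\mathrm{Lip}(v'-v)\leq g.$$

Consider a solution for $v'$. Where $\chi=1$ it is a solution for $v+s_1$.
By (\ref{e1}), $X(t)$ cannot cross from left to right an interval of
length $W$ on which $\chi=1$. Where $\chi=0$ it is a solution for
$v+g-g'$. By (\ref{e2}), $X(t)$ cannot cross from right to left an
interval of length $W$ on which $\chi=0$. Intervals of both kinds occur in
every period, so $X(t)$ is bounded for $t\geq0$. Consequently
$$r^-(v')=r^+(v')=c\in(a-\ep,a).$$

Now consider a solution for $v'+g'$. Since $v'+g'\geq v+s_2$, it satisfies
(\ref{e3}) by comparison. So the times at which $X(t)$ lies in a given
component of the support of $\chi$ are contained in an interval of length
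$(2W+2)/\kappa$.

There is a bound $M$ for $|\dot x|$ and $|\dot X|$ that does not depend on
$D$. During a time interval $[0,L]$ the solution meets at most $n=ML/D+2$
components of the support. Remove the corresponding time intervals from
$[0,L]$. At most $n+1$ intervals remain, and on each of them we have a
solution for $v+g$. By (\ref{e4}),
$$x(L)-x(0)\geq b_1L-C(n+1),\qquad C=W+(|b_1|+M)\frac{2W+2}\kappa.$$
Thus $r^-(v'+g')\geq b_1-CM/D$. The constants $C$ and $M$ do not depend on
$D$, so this exceeds $b$ for large $D$. The pair $(v',g')$ is then
admissible.

For the last assertion, reflect $(x,y)$ to $(-x,-y)$. This replaces
$\beta$ by $-\beta$ and $[a,b]$ by $[-b,-a]$, and it exchanges the roles
of $v$ and $v+g$. \qed

\begin{lem}\label{realize}
There is a $v\in\VV$ with $r^-(v)=a$ and $r^+(v)=b$.
\end{lem}

\noindent{\em Proof}: The constant pair $v_0=a-1$, $g_0=b-a+2$ is
admissible. Apply Lemma \ref{step} repeatedly, with $\ep=2^{-k}$ at step
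$k$, alternating between its two versions. We obtain admissible pairs
$(v_k,g_k)$, with $g_k<2^{-k}$ for $k\geq1$, such that $v_k$ increases and
$v_k+g_k$ decreases. Both sequences converge uniformly to the same
function $v$. Since $\mathrm{Lip}(v)\leq\sum g_k<\infty$, we have
$v\in\VV$.

By P2, we have $r^-(v)\geq r^-(v_k)>a-2^{-k}$ for odd $k$. Likewise
$r^+(v)\leq r^+(v_k+g_k)<b+2^{-k}$ for even $k\geq2$. So $r^-(v)\geq a$
and $r^+(v)\leq b$. On the other hand, P3 and admissibility give
$$r^-(v)\leq\liminf r^-(v_k)\leq a,\qquad
r^+(v)\geq\limsup r^+(v_k+g_k)\geq b.$$
Hence $r^-(v)=a$ and $r^+(v)=b$. \qed

\section{Proof of the main theorems}

We begin with Theorem \ref{main}. Suppose that $S=\rho(F)$.

If $\ell$ has rational slope, conjugation by an element of $GL(2,\Z)$
makes it horizontal. By Lemma \ref{horizontal} its height is rational, so
(a) holds.

If $\ell$ has irrational slope, either (c) holds or $\ell$ contains a
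rational point. This point belongs to $S$ by Lemma \ref{outside}. It is
not in the relative interior of $S$, by the theorem R3 of Le Calvez and
Tal. So (b) holds.

Conversely, every segment of type (c) is a rotation set by Lemma
\ref{realize}. The other two types are the classical examples R1, which we
recall. In case (a) we may assume that $S=[a,b]\times\{p/q\}$. Take
$F(x,y)=(x+\varphi(y),y+p/q)$, where $\varphi$ is continuous, has period
$1/q$ and has range $[a,b]$.

In case (b), let the endpoints be $p/q$ and $p/q+e$, with $p\in\Z^2$.
Slowing a linear flow to a stop at one point gives a time-one map
$G\in\HH$ whose rotation set is the segment from $0$ to $qe$ \cite{FM90}.
The map $z\mapsto G(qz)/q$ commutes with the translations in
$\frac1q\Z^2$. So $F(z)=G(qz)/q+p/q$ has rotation set $S$. Theorem
\ref{main} is proved.

\medskip

We now prove Theorem \ref{generic}. The segments whose line has a given
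rational slope, or passes through a given rational point, form a closed
nowhere dense set. Hence the segments of type (c) form a residual set, and
all of them are rotation sets.

For $m\geq1$, let $\HH_m$ be the set of $F\in\HH$ such that $|F(0)|\leq m$
and
$$|F^{\pm1}(z)-F^{\pm1}(z')|\leq m|z-z'|^{1/m}\quad\mbox{ for }
|z-z'|\leq1.$$
Each $\HH_m$ is compact. Their union contains every $F\in\HH$ such that
$F$ and $F^{-1}$ are locally H\"older. It is enough to show that the set
$\Sigma_m$ of segments realized in $\HH_m$ is nowhere dense.

Segments on lines of rational slope without rational points are dense
among all segments. Suppose that one of them, $S$, is a limit of segments
$\rho(F_n)$ with $F_n\in\HH_m$. We may assume that $F_n\to F\in\HH_m$.
Upper semicontinuity gives $S\subset\rho(F)$.

The rotation set is continuous at every map for which it has nonempty
interior \cite{MZ91}. Since $\rho(F_n)\to S$, the set $\rho(F)$ must have
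empty interior. It is therefore a segment on the line of $S$, which
contradicts Theorem \ref{main}. So the closure of $\Sigma_m$ misses a
dense set of segments, and Theorem \ref{generic} follows.

\section{Other problems and conjectures}

Theorem \ref{generic} shows that the classification for diffeomorphisms
must involve finer arithmetic than rational dependence. Its proof rules
out segments that are extremely well approximated by forbidden ones, but
it gives no rate. We do not know an exact criterion in any smoothness
class.

Our examples of type (c) preserve the linear foliation parallel to their
rotation set, so their orbits do not deviate at all in the transverse
direction. The following general statement is expected to hold; see
Kocsard \cite{Koc}, who proved it for minimal maps.

\begin{conj}
Let $\rho(F)$ be a segment on the line $\{w:\langle w,e\rangle=\beta\}$.
Then $\langle F^n(z)-z,e\rangle-n\beta$ is bounded, uniformly in $z$ and
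$n$.
\end{conj}

We do not prove it here. The method of Section 4 does not apply directly
to type (c), because the boundary dynamics then takes place on lines of
prime ends instead of circles. Lemma \ref{realize} shows that a
quasi-periodic family of homeomorphisms of the line need not have a single
rotation number.

\end{document}
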